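\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Coarse co-Hopficity of Fuchsian buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every coarse embedding of a Fuchsian building into itself, or into a Fuchsian building of no larger conformal dimension, is at bounded distance from an isomorphism. This answers a question of Kapovich and Lukyanenko about the Bourdon--Pajot buildings, for a wider class of maps than was asked. We also prove that conformal dimension is monotone under coarse embeddings between arbitrary one-ended hyperbolic groups.
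\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{co-Hopf} if each of its injective endomorphisms is an automorphism. By a theorem of Sela~\cite{Se}, torsion-free one-ended hyperbolic groups have this property. Kapovich and Lukyanenko~\cite{KL} proposed two large-scale versions of it.

A map $f:Y\to X$ of metric spaces is a \emph{coarse embedding} if there are non-decreasing unbounded functions $\alpha,\omega$, the \emph{controls} of $f$, with
\[
\alpha(d(y,y'))\le d(f(y),f(y'))\le\omega(d(y,y'))\qquad\text{for all }y,y'\in Y.
\]
It is a \emph{quasi-isometric embedding} if the controls can be taken affine, and it is \emph{coarsely surjective} if some bounded neighborhood of its image is all of $X$. A coarsely surjective coarse embedding between geodesic spaces is a quasi-isometry. The space $X$ is \emph{coarsely co-Hopf}, respectively \emph{quasi-isometrically co-Hopf}, if all coarse embeddings, respectively all quasi-isometric embeddings, $X\to X$ are coarsely surjective. The first property is the stronger one. A coarse embedding may distort distances arbitrarily, and between hyperbolic spaces it need not extend continuously to the boundary.

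\begin{example}
The hyperbolic space $\Hyp^d$ is coarsely co-Hopf, by a coarse form of invariance of domain \cite{KK,KL}. A regular tree of valence at least three is not even quasi-isometrically co-Hopf.
\end{example}

\begin{example}
For $p\ge5$ and $q\ge3$, the Bourdon--Pajot building $I_{p,q}$ is the simply connected complex made of regular right-angled hyperbolic $p$-gons in which every vertex link is the complete bipartite graph $K_{q,q}$. It has features of both spaces above, being a union of hyperbolic planes that branch along trees. Its boundary is the Menger curve, which embeds in each of its non-empty open subsets, so the topology of the boundary does not obstruct self-embeddings. Bourdon~\cite{B97} computed the conformal dimension
\[
\Confdim\partial I_{p,q}=1+\frac{\log(q-1)}{\operatorname{arccosh}((p-2)/2)} .
\]
\end{example}

\begin{example}\label{ex:fold}
A wall of $I_{p,q}$ cuts it into $q$ isomorphic pieces. Fold one piece onto another and fix the rest. The resulting map is Lipschitz and at most two-to-one, but it is not coarsely surjective. So a co-Hopf theorem for $I_{p,q}$ cannot hold for all Lipschitz maps with bounded fibers.
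\end{example}

Quasi-isometric co-Hopficity is known for non-uniform rank-one lattices that are not virtually free~\cite{KL}, for non-uniform lattices in higher-rank simple groups~\cite{FN}, and for mapping class groups outside a few sporadic cases~\cite{Bow}. For hyperbolic groups it is a delicate property: Stark and Woodhouse~\cite{SW} found one-ended examples in which a subgroup of finite index is isomorphic to one of infinite index. Merenkov~\cite{Me} and Hakobyan~\cite{Ha} constructed a carpet and a Menger curve all of whose quasisymmetric self-embeddings are onto, but these spaces do not come from groups.

Kapovich and Lukyanenko asked whether the buildings $I_{p,q}$ are quasi-isometrically co-Hopf \cite[Problem 1.12]{KL}; the question also appears in \cite{Me}. Bourdon and Pajot~\cite{BP00} had shown that quasi-isometries of $I_{p,q}$ are at bounded distance from automorphisms, and Xie~\cite{Xie} had extended this to all Fuchsian buildings. Both theorems assume coarse surjectivity from the start.

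Our main result is the following. The class of buildings is specified in Convention~\ref{conv}.

\begin{thm}\label{thm:A}
Let $X$ and $X'$ be Fuchsian buildings with $\Confdim\partial X\ge\Confdim\partial X'$. Then every coarse embedding $X\to X'$ is at bounded distance from an isomorphism. In particular, Fuchsian buildings are coarsely co-Hopf.
\end{thm}

Thus, for instance, $I_{5,3}$ and $I_{9,5}$ have the same conformal dimension, yet neither coarsely embeds in the other. The hypothesis on dimensions cannot be dropped, since $I_{p,q}$ is a convex subcomplex of $I_{p,q+1}$. Less obvious embeddings between these buildings are constructed in \cite{BBP}.

A quasisymmetric self-embedding of $\partial X$ extends to a quasi-isometric self-embedding of $X$ \cite{BS}. So we obtain the following, which also settles the Menger curve case of \cite[Problem 1.11]{KL}.

\begin{cor}
A uniform lattice in $I_{p,q}$ is a coarsely co-Hopf hyperbolic group. Its boundary is a Menger curve, and every quasisymmetric embedding of this curve into itself is onto.
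\end{cor}

Theorem~\ref{thm:A} comes from a statement about buildings of any dimension, in which the source need not be a building or even hyperbolic. A \emph{model complex} is a contractible, locally finite polyhedral complex with finitely many orbits of cells under its automorphism group. If $Y$ is a model complex of dimension $d$, let $r(Y)\in[1,\infty]$ be the infimum of the $r\ge1$ for which $Y$ carries a non-zero $d$-cycle with coefficients in $\ell^r$. Call $Y$ \emph{rigid} if each of its self-quasi-isometries is at bounded distance from an automorphism.

\begin{thm}\label{thm:B}
Let $X$ be a hyperbolic building, let $Y$ be a model complex of the same dimension, and let $f:Y\to X$ be a coarse embedding. Then $r(Y)\ge r(X)$. If $r(Y)=r(X)$, then $Y$ is quasi-isometric to $X$. If in addition $X$ is rigid, then $f$ itself is a quasi-isometry.
\end{thm}

Theorem~\ref{thm:A} implies that coarse embeddings between Fuchsian buildings cannot lower conformal dimension. This part turns out to be true in general. Here and below, $\Confdim$ is the Ahlfors regular conformal dimension.

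\begin{thm}\label{thm:C}
Let $G$ be a one-ended hyperbolic group and $H$ a non-elementary hyperbolic group. If there is a coarse embedding $G\to H$, or merely a Lipschitz map with fibers of bounded cardinality, then $\Confdim\partial G\le\Confdim\partial H$.
\end{thm}

This applies, for example, to one-ended hyperbolic subgroups of $H$, however distorted. For quasi-isometric embeddings the inequality is classical. For coarse embeddings, Pansu~\cite{Pa} proved it with $\Confdim\partial G$ replaced by a cohomological exponent that can be smaller. The Poincar\'e profiles of Hume, Mackay and Tessera~\cite{HMT} give it when $\partial G$ satisfies a suitable Poincar\'e inequality; see also \cite{HM}. We know of no earlier proof of the general case.

\begin{conv}\label{conv}
A \emph{hyperbolic building} is a locally finite, thick, regular building whose Weyl group is the reflection group of a compact convex polytope in $\Hyp^d$, $d\ge2$, and whose automorphism group contains a uniform lattice. It is \emph{Fuchsian} if $d=2$. In a model complex we measure distances in the graph whose vertices are the cells, two cells being adjacent when one is a face of the other. Maps between model complexes are maps between their sets of cells.
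\end{conv}

We now describe the proof of Theorem~\ref{thm:B}. It makes no use of boundary maps. As in \cite{KK,KL}, a coarse embedding acts injectively on top-dimensional cycles. Each chamber $x$ of a building carries a standard cycle $z_x$, which has the least $\ell^r$-norm among the cycles equal to $1$ at $x$. Its mass $\Theta(r)=\|z_x\|_r^r$ tends to infinity as $r$ decreases to $r(X)$. These cycles and this exponent are well known; see \cite{B00,Dy,LN}.

Our key estimate, Proposition~\ref{prop:key}, says that any cycle has only an $O(1/\Theta(r))$ fraction of its mass near its own zeros. So the image of $f$ contains large balls, up to a fixed error, and almost all the mass of $f_*z_x$ lies deep inside such balls. If $Y=X$ is rigid, then $f$ acts on these balls as an automorphism, and it follows that $\|f_*z_x\|_r^r\le\Theta(r)+O(1)$. For a suitable $x$ the cycle $f_*z_x$ takes the value $\pm1$, so its mass is within a constant of the minimum. This is impossible if it vanishes on even one chamber.

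The proof of Theorem~\ref{thm:C} is independent of this argument. It combines the description of conformal dimension by combinatorial modulus with a counting argument, in the spirit of \cite{HS}.

We do not obtain a full large-scale analogue of Sela's theorem. Our key estimate relies on the structure of a building, and we leave the following open.

\begin{prob}
Is every one-ended hyperbolic group that does not split over a two-ended subgroup coarsely co-Hopf?
\end{prob}

\section{Geometric Objects}

\subsection{Buildings}
We refer to \cite{Da} for background. Let $P\subset\Hyp^d$ be a compact Coxeter polytope, $(W,S)$ its reflection group, and $\ell$ the word length. Write $u\le v$ if $\ell(v)=\ell(u)+\ell(u^{-1}v)$. Equivalently, every wall separating $P$ from $uP$ also separates $P$ from $vP$.

Let $X$ be a hyperbolic building of type $(W,S)$. It is a Gromov-hyperbolic model complex whose $d$-cells, the \emph{chambers}, are copies of $P$. Each $(d-1)$-cell has a type $s\in S$. The set of chambers containing it is an \emph{$s$-panel}, and has $q_s+1\ge3$ elements. For a reduced word $w=s_1\cdots s_n$ put $q_w=q_{s_1}\cdots q_{s_n}$. Then $q_{uv}\le q_uq_v$, with equality if $u\le uv$.

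Let $\delta$ be the $W$-valued distance between chambers, and fix a chamber $o$. There are exactly $q_w$ chambers $c$ with $\delta(o,c)=w$. Each $s$-panel has a unique chamber closest to $o$, called its \emph{gate}. If the gate is at distance $w$ from $o$, then $w<ws$, and the other $q_s$ chambers of the panel are at distance $ws$. Put
\[
\Theta(r)=\sum_{w\in W}q_w^{1-r},\qquad r_X=\inf\{r:\Theta(r)<\infty\}.
\]

\begin{lem}\label{lem:theta}
We have $1<r_X<\infty$ and $\Theta(r_X)=\infty$. Hence $\Theta(r)\to\infty$ as $r\downarrow r_X$.
\end{lem}

\begin{proof}
The first assertion holds because $W$ has exponential growth and $2^{\ell(w)}\le q_w\le(\max q_s)^{\ell(w)}$. The numbers $a_n(r)=\sum_{\ell(w)=n}q_w^{1-r}$ satisfy $a_{m+n}\le a_ma_n$. So $\Theta(r)<\infty$ if and only if $a_n(r)<1$ for some $n$, and this is an open condition on $r$.
\end{proof}

We will use the following two known results.

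\begin{thm}[Bourdon \cite{B97,B00}]\label{thm:bourdon}
If $X$ is a Fuchsian building, then $\Confdim\partial X=1+1/(r_X-1)$.
\end{thm}

\begin{thm}[Bourdon--Pajot \cite{BP00}, Xie \cite{Xie}]\label{thm:xie}
Every quasi-isometry between Fuchsian buildings is at bounded distance from an isomorphism.
\end{thm}

\subsection{Shadows}
In this subsection distances are measured in $\Hyp^d$. Fix $x_0\in P$ and $\epsilon>0$ with $B(x_0,2\epsilon)\subset P$. The \emph{shadow} of $u\in W$ is
\[
\Sh(u)=\{v\in W:\ [x_0,vx_0]\text{ meets }B(ux_0,\epsilon)\}.
\]
Part (3) below is a form of Sullivan's shadow lemma.

\begin{lem}\label{lem:shadow}
There are $L,\kappa>0$ with the following properties.
\begin{enumerate}
\item If $v\in\Sh(u)$, then $u\le v$.
\item If $\Sh(u)\cap\Sh(u')\ne\emptyset$ and $d(x_0,u'x_0)\ge d(x_0,ux_0)+L$, then $u\le u's$ for every $s\in S$.
\item For all $u\in W$ and $r\in(r_X,r_X+1]$, we have $\sum_{v\in\Sh(u)}q_v^{1-r}\ge\kappa\, q_u^{1-r}\,\Theta(r)$.
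\end{enumerate}
\end{lem}

\begin{proof}
Let $v\in\Sh(u)$, and let $M$ be a wall separating $P$ from $uP$. At some time $t_0$ the geodesic $[x_0,vx_0]$ is in $B(ux_0,\epsilon)$. By then it has crossed $M$, and it never crosses back. This proves (1).

If the crossing occurs at time $t_M$, then the hyperbolic sine of the distance to $M$ at time $t$ is a constant multiple of $\sinh(t-t_M)$. At time $t_0$ the distance is at least $\epsilon$, so at time $t\ge t_0$ its hyperbolic sine is at least $e^{t-t_0}\sinh\epsilon$. In the situation of (2), take $v$ in both shadows. The geodesic meets $B(u'x_0,\epsilon)$ at a time $t\ge t_0+L-2\epsilon$. If $L$ is large, all chambers adjacent to $u'P$ therefore lie beyond $M$. This proves (2).

For (3), consider the points $z$ such that $[u^{-1}x_0,z]$ meets $B(x_0,\epsilon)$. They include a half-space at bounded distance from $x_0$, on the side opposite to $u^{-1}x_0$. By compactness of the sphere of directions at $x_0$, we may take this half-space $H$ from a finite list. If $v'x_0\in H$, then $uv'\in\Sh(u)$, and $q_{uv'}=q_uq_{v'}$ by (1). So it suffices to show that $\Theta(r)\le C\sum_{v'x_0\in H}q_{v'}^{1-r}$ for each $H$ in the list.

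Take two hyperbolic elements of $W$ with distinct attracting points, whose repelling points lie in the interior of $\partial_\infty H$. High powers $g_1,g_2$ of them satisfy $g_1H\cup g_2H=\Hyp^d$. Since $q_{g_iv'}\ge q_{v'}/q_{g_i}$, the required bound follows.
\end{proof}

\subsection{Limits of coarse embeddings}
Let $Y$ be a model complex, $X$ a hyperbolic building, and $f:Y\to X$ a coarse embedding.

\begin{defi}
A chamber $c$ of $X$ is \emph{$(R,D)$-covered} if every chamber within distance $R$ of $c$ lies within distance $D$ of $f(Y)$.
\end{defi}

\begin{lem}\label{lem:limit}
Fix $D$, and suppose that for each $n$ we are given an $(n,D)$-covered chamber $c_n$. After passing to a subsequence, there are automorphisms $a_n$ of $Y$ and $b_n$ of $X$ such that $b_nc_n$ is constant and $b_nfa_n$ converges pointwise to a quasi-isometry $F:Y\to X$. The constants of $F$ depend only on $D$ and the controls of $f$.
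\end{lem}

\begin{proof}
Choose $x_n\in Y$ with $d(f(x_n),c_n)\le D$. After passing to a subsequence, we can choose $a_n,b_n$ so that $a_n^{-1}x_n$ and $b_nc_n$ are constant. By local finiteness, a further subsequence of $b_nfa_n$ converges pointwise to a map $F$ with the same controls as $f$.

A given chamber $c$ lies, for large $n$, within distance $D$ of a point $b_nfa_n(y_n)$. The lower control keeps $y_n$ in a bounded set, so $c$ is within distance $D$ of $F(Y)$. Thus $F$ is a coarsely surjective coarse embedding of graphs, and hence a quasi-isometry.
\end{proof}

\begin{lem}\label{lem:local}
Suppose that $Y=X$ is rigid, and fix $D$. There is a constant $E$ such that for every $R_1$ there is an $R$ with the following property. If $c$ is $(R,D)$-covered, then some automorphism $g$ of $X$ satisfies $d(f(x),g(x))\le E$ for all $x\in B(g^{-1}c,R_1)$.
\end{lem}

\begin{proof}
Any limit $F$ as in Lemma~\ref{lem:limit} is at bounded distance from an automorphism $g_0$. The quasi-isometry $g_0^{-1}F$ fixes $\partial X$ pointwise, and every cell is uniformly close to the three sides of some ideal triangle. By the Morse lemma, $d(F,g_0)\le E$, where $E$ depends only on the constants of $F$.

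If the lemma failed for this $E$ and some $R_1$, there would be $(n,D)$-covered chambers $c_n$ violating it. Apply Lemma~\ref{lem:limit} to them. For large $n$, the automorphism $g=b_n^{-1}g_0a_n^{-1}$ has the required property at $c_n$, which is a contradiction.
\end{proof}

\section{Top-Dimensional Cycles}

A \emph{cycle} in a model complex of dimension $d$ will always mean a real cellular $d$-chain with zero boundary. Its support may be infinite. We fix orientations and regard a cycle as a function on the $d$-cells.

\subsection{Pushing cycles forward}
The following lemma uses the standard chain maps of coarse topology; compare \cite{KK}.

\begin{lem}\label{lem:push}
Let $f:Y\to X$ be a coarse embedding between model complexes of dimension $d$. There are constants $D,K$ and a linear map $f_*$ from cycles of $Y$ to cycles of $X$ such that:
\begin{enumerate}
\item $f_*y$ is supported within distance $D$ of $f(Y)$;
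\item $\|f_*y\|_r\le K\|y\|_r$ for all $r\ge1$;
\item $f_*$ is injective;
\item if $Y=X$, then for every $E$ there is an $R_0$ with the following property. If $x$ is a $d$-cell and $g$ is an automorphism with $d(f,g)\le E$ on $B(x,R_0)$, then $|(f_*y)(gx)|=|y(x)|$ for all cycles $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Model complexes are uniformly contractible. By induction on skeleta we can therefore build an augmentation-preserving integral chain map $f_\#$, such that $f_\#\sigma$ is supported within a fixed distance $D$ of $f(\sigma)$ for every cell $\sigma$. At each stage there are only finitely many boundaries to fill, up to automorphisms, so we can keep the coefficients bounded.

Since $f$ is a coarse embedding, each row and each column of the matrix of $f_\#$ has a bounded number of non-zero entries. So $f_\#$ acts on infinite chains, and its restriction $f_*$ to cycles satisfies (1) and (2).

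Let $X_0\subset X$ be the subcomplex generated by the cells within distance $D$ of $f(Y)$, and let $e:X_0\to Y$ be a coarse inverse of $f$. Uniform contractibility of $Y$ gives a chain map $e_\#$ in the same way. It also gives a chain homotopy $h$ from $e_\#f_\#$ to the identity that moves supports by a bounded amount. For a cycle $y$ we have $\partial y=0$, and $hy=0$ because $Y$ has no $(d+1)$-cells. Hence $e_\#f_\#y=y$, which proves (3).

In the situation of (4), let $y_0$ be the restriction of $y$ to $B(x,R_0-1)$. On the subcomplex generated by the $d$-cells of this ball, build a chain homotopy $h$ from $f_\#$ to $g_\#$. We can arrange that $h\sigma$ is supported near $g\sigma$, within a distance that does not depend on $R_0$. Again $h$ vanishes on $d$-cells, so
\[
f_\#y_0-g_\#y_0=h\,\partial y_0 .
\]
The support of $\partial y_0$ is at distance at least $R_0-2$ from $x$. So for large $R_0$ the right side vanishes at $gx$. The chain $f_\#(y-y_0)$ also vanishes at $gx$, by the lower control of $f$ and because $d(f(x),gx)\le E$. Therefore $(f_*y)(gx)=(g_\#y_0)(gx)=\pm y(x)$.
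\end{proof}

\subsection{Cycles in a building}
Let $X$ be a hyperbolic building. Orient every chamber by its type-preserving identification with $P$. Then a function on chambers is a cycle if and only if its sum over every panel is zero. The \emph{standard cycle} of a chamber $x$ is
\[
z_x(c)=(-1)^{\ell(w)}/q_w,\qquad\text{where }w=\delta(x,c).
\]
It satisfies $\|z_x\|_r^r=\Theta(r)$ and $z_x(x)=1$, while $|z_x(c)|<1$ for $c\ne x$.

Fix a base chamber $o$, a cycle $y$ and an exponent $r\ge1$. Put
\[
m(c)=y(c)/z_o(c),\qquad\Phi(w)=\frac1{q_w}\sum_{\delta(o,c)=w}|m(c)|^r .
\]
Then
\begin{equation}\label{eq:norm}
\|y\|_r^r=\sum_{w\in W}q_w^{1-r}\,\Phi(w).
\end{equation}
Let $\pi$ be an $s$-panel with gate $c_0$ and other chambers $c_1,\dots,c_{q_s}$. The cycle condition says that $m(c_0)$ is the average of $m(c_1),\dots,m(c_{q_s})$. In other words, $m$ is a martingale indexed by $(W,\le)$. In particular, the average of $m$ over the chambers at distance $w$ from $o$ equals $y(o)$, for every $w$. By convexity,
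\[
\gamma(\pi):=\frac1{q_s}\sum_{i=1}^{q_s}|m(c_i)|^r-|m(c_0)|^r\ \ge\ 0 .
\]
If $w<ws$, then
\begin{equation}\label{eq:incr}
\Phi(ws)-\Phi(w)=\frac1{q_w}\sum_\pi\gamma(\pi),
\end{equation}
where $\pi$ runs over the $s$-panels whose gate is at distance $w$ from $o$. So $\Phi$ is non-decreasing on $(W,\le)$.

\begin{lem}\label{lem:exponent}
The building $X$ has a non-zero cycle in $\ell^r$ if and only if $r>r_X$. In particular, $r(X)=r_X$.
\end{lem}

\begin{proof}
If $r>r_X$, then $z_x\in\ell^r$. Conversely, given a non-zero cycle $y$, choose $o$ with $y(o)\ne0$. Then \eqref{eq:norm} and monotonicity of $\Phi$ give $\|y\|_r^r\ge|y(o)|^r\,\Theta(r)$. Now apply Lemma~\ref{lem:theta}.
\end{proof}

\begin{lem}\label{lem:increments}
There is a constant $C$, depending only on $X$, such that for all $r\in(r_X,r_X+1]$ and all cycles $y\in\ell^r$,
\[
\sum_{(w,s):\,w<ws}q_w^{1-r}\bigl(\Phi(ws)-\Phi(w)\bigr)\le\frac{C\,\|y\|_r^r}{\Theta(r)} .
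\]
\end{lem}

\begin{proof}
Fix $v\in W$, and consider the pairs $(w,s)$ with $w<ws$ and $v\in\Sh(ws)$. Sort them into classes according to the integer part $j$ of $d(x_0,wsx_0)/L$. The points $wsx_0$ of one class lie near a geodesic segment of bounded length, so each class has at most $N$ elements, for some $N$ depending only on $W$.

From each non-empty class choose a pair with the largest increment $\Phi(ws)-\Phi(w)$. By parts (1) and (2) of Lemma~\ref{lem:shadow}, the chosen pairs with $j$ even form a chain
\[
w_1<w_1s_1\le w_2<w_2s_2\le\dots\le v .
\]
So their increments add up to at most $\Phi(v)$. The same holds for $j$ odd. Hence
\[
\sum_{(w,s):\,w<ws,\ v\in\Sh(ws)}\bigl(\Phi(ws)-\Phi(w)\bigr)\le2N\,\Phi(v).
\]
Multiply by $q_v^{1-r}$ and sum over $v$. By \eqref{eq:norm}, the right side becomes $2N\|y\|_r^r$. By Lemma~\ref{lem:shadow}(3), the left side becomes at least
\[
\kappa\,\Theta(r)\sum_{(w,s):\,w<ws}q_{ws}^{1-r}\bigl(\Phi(ws)-\Phi(w)\bigr).
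\]
Since $q_{ws}/q_w$ is bounded, the lemma follows.
\end{proof}

For a cycle $y$, let $Z_R(y)$ be the set of chambers that lie within distance $R$ of a chamber on which $y$ vanishes.

\begin{prop}\label{prop:key}
For every $R$ there is a constant $C_R$ such that for all $r\in(r_X,r_X+1]$ and all cycles $y\in\ell^r$,
\[
\sum_{c\in Z_R(y)}|y(c)|^r\le\frac{C_R\,\|y\|_r^r}{\Theta(r)} .
\]
\end{prop}

\begin{proof}
All constants in this proof depend only on $X$ and $R$. Let $c\in Z_R(y)$ with $y(c)\ne0$. There is a gallery $c=b_0,b_1,\dots,b_n$ with $m(b_n)=0$, whose length $n$ is at most a constant $n_0\ge2$. Let $j<n$ be the last index with $|m(b_j)|\ge(1-j/n)|m(c)|$. Then
\[
|m(b_j)|\ge|m(c)|/n_0,\qquad|m(b_{j+1})|\le(1-1/n_0)\,|m(b_j)| .
\]

Let $\pi=\pi(c)$ be the panel containing $b_j$ and $b_{j+1}$. Divide the values of $m$ on $\pi$ by their largest absolute value. The result lies in the set of vectors that have sup-norm $1$, have an entry of absolute value at most $1-1/n_0$, and have gate entry equal to the average of the other entries. This set is compact and contains no constant vector. Since $r_X>1$, the function $t\mapsto|t|^r$ is strictly convex for every $r\in[r_X,r_X+1]$. So $\gamma$ has a positive lower bound on this set, uniformly in $r$. We conclude that
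\[
|m(c)|^r\le C_1\,\gamma(\pi(c)).
\]

Let $w(\pi)$ be the distance from $o$ to the gate of $\pi$. The panel $\pi(c)$ is at bounded distance from $c$, so $q_{w(\pi(c))}$ and $q_{\delta(o,c)}$ have bounded ratio. For the same reason, each panel equals $\pi(c)$ for only a bounded number of chambers $c$. Using \eqref{eq:incr}, we get
\[
\sum_{c\in Z_R(y)}|y(c)|^r\le C_2\sum_\pi q_{w(\pi)}^{-r}\,\gamma(\pi)=C_2\sum_{(w,s):\,w<ws}q_w^{1-r}\bigl(\Phi(ws)-\Phi(w)\bigr).
\]
Lemma~\ref{lem:increments} completes the proof.
\end{proof}

\begin{lem}\label{lem:nozero}
Let $y$ be a cycle with $|y(o)|=1$ for some chamber $o$. Suppose there is a constant $C$ such that $\|y\|_r^r\le\Theta(r)+C$ for all $r\in(r_X,r_X+1]$. Then $y$ vanishes on no chamber.
\end{lem}

\begin{proof}
Use $o$ as the base chamber. Then $\Phi\ge1$, and \eqref{eq:norm} gives
\[
\sum_{w\in W}q_w^{1-r}\bigl(\Phi(w)-1\bigr)\le C .
\]
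Suppose that $y(c)=0$, and let $u=\delta(o,c)$. The $q_u$ values of $m$ at distance $u$ from $o$ have average $\pm1$, and one of them is zero. By convexity,
\[
\Phi(u)\ge\Bigl(\frac{q_u}{q_u-1}\Bigr)^{r-1}\ge\Bigl(\frac{q_u}{q_u-1}\Bigr)^{r_X-1}=:1+\eta,
\]
where $\eta>0$ does not depend on $r$. Then $\Phi(v)\ge1+\eta$ for all $v\in\Sh(u)$, and Lemma~\ref{lem:shadow}(3) gives $\eta\,\kappa\,q_u^{1-r}\,\Theta(r)\le C$. As $r\downarrow r_X$, this contradicts Lemma~\ref{lem:theta}.
\end{proof}

\section{Conformal Dimension}

This section proves Theorem~\ref{thm:C} and is not used in the next one.

Let $Z$ be a compact, doubling, uniformly perfect metric space of diameter less than $1$. For $n\ge0$ let $V_n$ be a maximal $10^{-n}$-separated subset. For $v\in V_n$ put $\rho(v)=10^{-n}$, and let $B_v$ be the open ball $B(v,2\rho(v))$. The \emph{hyperbolic filling} of $Z$ is the graph with vertex set $\bigsqcup_nV_n$, in which two vertices of equal or consecutive levels are adjacent when their balls meet. Its base point $e$ is the vertex of level $0$. We use two known facts.

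\smallskip
\textbf{(F1)} \cite{BP03} The filling is a hyperbolic graph of bounded degree. If $Z$ is quasisymmetric to the boundary of a hyperbolic group, then the filling is quasi-isometric to that group. The Gromov product of two vertices satisfies
\[
10^{-(v|v')_e}\le C\bigl(d_Z(v,v')+\rho(v)+\rho(v')\bigr).
\]

\smallskip
\textbf{(F2)} (Keith--Kleiner; see \cite[Section 3]{BK} and \cite{CP}.) Let $Z$ be the boundary of a one-ended hyperbolic group with a visual metric, and let $d_0>0$ be small enough. For a curve $\gamma$, let $V_n(\gamma)$ be the set of $v\in V_n$ such that $B_v$ meets $\gamma$. Let $M_p(n)$ be the infimum of $\sum_{V_n}\lambda^p$ over the functions $\lambda\ge0$ on $V_n$ that satisfy $\sum_{V_n(\gamma)}\lambda\ge1$ for all curves $\gamma$ of diameter at least $d_0$. If $p\ge1$ and $M_p(n)\to0$, then $\Confdim Z\le p$.

\smallskip
The next lemma says that a map with bounded fibers cannot send all of a binary tree far in one direction.

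\begin{lem}\label{lem:tree}
Let $\mathcal H$ be a hyperbolic graph of bounded degree with base point $e$, let $T$ be the rooted binary tree, and let $L,M\ge1$. There is a constant $C$ with the following property. Suppose $h:T\to\mathcal H$ is $L$-Lipschitz, is at most $M$-to-one, and sends the root into $B(e,L)$. Then for every vertex $y\in\mathcal H$ there is a ray $t_0,t_1,\dots$ from the root with $(h(t_n)|y)_e\le C$ for all $n$.
\end{lem}

\begin{proof}
Let $\sigma$ be a geodesic from $e$ to $y$. Let $\Delta$ bound the degrees in $\mathcal H$, and choose $\theta\in(0,1)$ with $\Delta^\theta\le3/2$. Level $n$ of $T$ is mapped into $B(e,L(n+1))$. This ball contains at most $C_1(n+1)(3/2)^n$ vertices within distance $\theta n$ of $\sigma$. For a uniformly random ray, the probability that $d(h(t_n),\sigma)\le\theta n$ is therefore at most $C_1M(n+1)(3/4)^n$. This is summable. So there is an $n_0$, independent of $h$ and $y$, and a ray for which $y_n=h(t_n)$ satisfies
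\[
d(y_n,\sigma)>\theta n\qquad\text{for all }n\ge n_0 .
\]

Let $k$ be a large integer, to be chosen. If $d(e,y)\le k$, then all Gromov products with $y$ are at most $k$. Otherwise let $x$ be the point of $\sigma$ at distance $k$ from $e$. Put $y_{-1}=e$. We have $(y_{j-1}|y_j)_x\ge d(y_j,x)-L$. Moreover $d(y_j,x)\ge k-L(j+1)$ for all $j$, and $d(y_j,x)\ge\theta j$ for $j\ge n_0$.

For a small $a>0$ depending only on $\mathcal H$, the usual chain inequality for visual metrics \cite[Chapter 7]{GH} gives
\[
\exp\bigl(-a(e|y_n)_x\bigr)\le2\sum_{j\ge0}\exp\bigl(-a(y_{j-1}|y_j)_x\bigr).
\]
By the bounds above and dominated convergence, the right side tends to zero as $k\to\infty$, uniformly in $h$ and $y$. Fix $k$ so large that $(e|y_n)_x$ exceeds the hyperbolicity constant $\delta_0$ for all $n$. Since $(e|y)_x=0$, hyperbolicity gives $(y_n|y)_x\le\delta_0$. Hence $(y_n|y)_e\le k+\delta_0$.
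\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $p>\Confdim\partial H$. Choose an Ahlfors regular metric of dimension less than $p$ in the conformal gauge of $\partial H$, and let $\mathcal H$ be its filling. Then $\sum_{y\in\mathcal H}\rho(y)^p<\infty$. Let $\mathcal G=\bigsqcup V_n$ be the filling of $\partial G$ with a visual metric. By (F1) we have a Lipschitz map $f:\mathcal G\to\mathcal H$ with fibers of bounded cardinality. So $\lambda=\rho\circ f$ lies in $\ell^p(\mathcal G)$, and
\begin{equation}\label{eq:tail}
\sum_{V_n}\lambda^p\longrightarrow0 .
\end{equation}

Let $\gamma\subset\partial G$ be a curve of diameter at least $d_0$. For each finite binary word $t$ we choose a point $x_t\in\gamma$, as follows. The point $x_\emptyset$ is arbitrary. We put $x_{t0}=x_t$, and take $x_{t1}$ at distance $\frac12d_0\,10^{-|t|}$ from $x_t$, which is possible since $\gamma$ is connected. The points attached to distinct words of length $n$ are then at least $\frac13d_0\,10^{-n}$ apart.

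Choose $v_t\in V_{|t|}$ within distance $10^{-|t|}$ of $x_t$. The map $t\mapsto v_t$ sends edges of $T$ to edges of $\mathcal G$, and its fibers have bounded cardinality because $\partial G$ is doubling. So Lemma~\ref{lem:tree} applies to $h(t)=f(v_t)$, with constants independent of $\gamma$.

Fix $n$ and a vertex $v\in V_n(\gamma)$. Applying the lemma with $y=f(v)$, we find $v'\in V_n(\gamma)$ with $(f(v)|f(v'))_e\le C$. The set $V_n(\gamma)$ spans a connected subgraph of $\mathcal G$, so it contains a simple path from $v$ to $v'$. If $b,b'$ are consecutive vertices of this path, then $f(b)$ and $f(b')$ are at bounded distance in $\mathcal H$. The corresponding points of $\partial H$ are then at distance at most a constant times $\lambda(b)$. Adding these bounds along the path and using (F1), we obtain
\[
\sum_{V_n(\gamma)}\lambda\ \ge\ \eta
\]
for some $\eta>0$ independent of $n$ and $\gamma$. Together with \eqref{eq:tail}, this forces $p>1$ and $M_p(n)\to0$. By (F2), $\Confdim\partial G\le p$.
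\end{proof}

\section{Main Result}

\begin{prop}\label{prop:covered}
Let $X$ be a hyperbolic building, $Y$ a model complex of the same dimension, and $f:Y\to X$ a coarse embedding. Let $D$ be as in Lemma~\ref{lem:push}. Then $r(Y)\ge r_X$. If $r(Y)=r_X$, then $X$ has an $(R,D)$-covered chamber for every $R$.
\end{prop}

\begin{proof}
If $y$ is a non-zero $\ell^r$ cycle of $Y$, then $f_*y$ is a non-zero $\ell^r$ cycle of $X$, by Lemma~\ref{lem:push}. So $r>r_X$, by Lemma~\ref{lem:exponent}.

Suppose that $r(Y)=r_X$, and fix $R$. Choose $r\in(r_X,r_X+1]$ with $\Theta(r)>C_R$, and a non-zero $\ell^r$ cycle $y$ of $Y$. By Proposition~\ref{prop:key}, the set $Z_R(f_*y)$ does not carry all the mass of $f_*y$. So some chamber lies outside it. By Lemma~\ref{lem:push}(1), every such chamber is $(R,D)$-covered.
\end{proof}

\begin{thm}[Coarse co-Hopficity]\label{thm:cohopf}
Every rigid hyperbolic building $X$ is coarsely co-Hopf.
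\end{thm}

\begin{proof}
Let $f:X\to X$ be a coarse embedding. We choose constants in the following order. Let $D,K$ be given by Lemma~\ref{lem:push}, let $E$ be given by Lemma~\ref{lem:local}, and let $R_0$ be given by Lemma~\ref{lem:push}(4) for this $E$. Finally, let $R$ be given by Lemma~\ref{lem:local} for $R_1=R_0+2E$.

Let $\mathcal C$ be the set of $(R,D)$-covered chambers. It is non-empty by Proposition~\ref{prop:covered}. For each $c\in\mathcal C$, choose an automorphism $g_c$ as in Lemma~\ref{lem:local}, and put $\psi(c)=g_c^{-1}c$. By Lemma~\ref{lem:push}(4),
\begin{equation}\label{eq:copy}
|(f_*y)(c)|=|y(\psi(c))|\qquad\text{for all cycles }y\text{ and all }c\in\mathcal C .
\end{equation}

We claim that $\psi$ is injective. Suppose that $\psi(c)=\psi(c')=x$. Both $c$ and $c'$ are within distance $E$ of $f(x)$, so $x'=g_c^{-1}c'$ is within distance $2E$ of $x$. Thus $d(f,g_c)\le E$ on $B(x',R_0)$, and Lemma~\ref{lem:push}(4) gives $|(f_*y)(c')|=|y(x')|$ for all cycles $y$. Comparing with \eqref{eq:copy}, we get $|y(x')|=|y(x)|$ for all $y$. Taking $y=z_x$ shows that $x'=x$. Hence $c'=g_cx=c$, as claimed.

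Now fix $o\in\mathcal C$, and put $x=\psi(o)$ and $y=f_*z_x$. By \eqref{eq:copy}, $|y(o)|=1$. Let $r\in(r_X,r_X+1]$. Since $\psi$ is injective, \eqref{eq:copy} gives
\[
\sum_{c\in\mathcal C}|y(c)|^r\le\|z_x\|_r^r=\Theta(r).
\]
By Lemma~\ref{lem:push}(1), every chamber outside $\mathcal C$ belongs to $Z_R(y)$. So Proposition~\ref{prop:key} and Lemma~\ref{lem:push}(2) give
\[
\sum_{c\notin\mathcal C}|y(c)|^r\le\frac{C_R\,\|y\|_r^r}{\Theta(r)}\le C_R\,K^r .
\]
Adding the two estimates, we get $\|y\|_r^r\le\Theta(r)+C$ with $C$ independent of $r$. By Lemma~\ref{lem:nozero}, the cycle $y$ vanishes on no chamber. By Lemma~\ref{lem:push}(1), every chamber lies within distance $D$ of $f(X)$. So $f$ is coarsely surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Lemma~\ref{lem:exponent} and Proposition~\ref{prop:covered} give $r(Y)\ge r(X)$. If equality holds, then Proposition~\ref{prop:covered} and Lemma~\ref{lem:limit} produce a quasi-isometry $Y\to X$. Let $F:X\to Y$ be a coarse inverse of it. If $X$ is rigid, then $f\circ F$ is coarsely surjective by Theorem~\ref{thm:cohopf}. So $f$ is coarsely surjective, and hence is a quasi-isometry.
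\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $f:X\to X'$ be a coarse embedding. By Theorem~\ref{thm:bourdon} and Lemma~\ref{lem:exponent}, the hypothesis means that $r(X)\le r(X')$. The building $X'$ is rigid by Theorem~\ref{thm:xie}. So Theorem~\ref{thm:B} shows that $r(X)=r(X')$ and that $f$ is a quasi-isometry. By Theorem~\ref{thm:xie} again, $f$ is at bounded distance from an isomorphism.
\end{proof}

\end{document}
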